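\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,stmaryrd,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\ii}{\mathsf i}
\newcommand{\dd}{\mathsf d}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Gibbs measures and bulk universality for discrete $\beta$-corners processes}
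\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A discrete $\beta$-corners process can be viewed as a random lozenge tiling with a long-range interaction, which disappears only when $\beta=2$. We prove that for every $\beta>0$, and every slope at which all three lozenges have positive density, this interaction has exactly one ergodic translation-invariant Gibbs measure, and that this measure is extremal. We deduce that corners processes with arbitrary weights on the top and bottom levels, and slowly varying weights on the other levels, converge locally to these measures at all but a vanishing fraction of the points of the liquid region. The limit depends only on $\beta$ and on the slope of the limit shape.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}
Fix $\theta=\beta/2>0$ and integers $0\le N_0<N$, and let $\br{a,b}$ denote the set of integers in $[a,b]$. We study random arrays $\bl=(\lambda^{N_0},\dots,\lambda^N)$ in which $\lambda^t$ is a partition with at most $t$ parts, consecutive levels interlace, and
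\begin{equation}\label{Model}
\PP_N(\bl)\propto W(\bl)\prod_{t=N_0}^{N-1}J_{\lambda^{t+1}/\lambda^t}(1).
\end{equation}
Here $J_{\lambda/\mu}(1)$ is the skew Jack polynomial with parameter $\theta$ in a single variable. The weight $W\ge0$ is required to make (\ref{Model}) normalizable and to satisfy, for a constant $C_0$ independent of $N$,
\begin{equation}\label{Slow}
W(\tilde\bl)\le e^{C_0/N}W(\bl)\ \text{ if $\bl$ and $\tilde\bl$ differ by one box on a level $t\in\br{N_0+1,N-1}$.}
\end{equation}
The dependence of $W$ on the top and bottom levels is unrestricted. In particular, these levels may be deterministic.

The {\em discrete $\beta$-corners processes} of Dimitrov and Knizel \cite[(1.5)]{DK21} have this form, with $W$ depending only on the top and bottom levels. They are multi-level extensions of the discrete $\beta$-ensembles of Borodin, Gorin and Guionnet \cite{BGG}, and they discretize the joint law of the eigenvalues of the corners of a random matrix. The multi-level loop equations of \cite{DK21} are derived for a larger class \cite[(2.1)]{DK21}, which has a one-particle weight $w_t$ on every level. That class satisfies (\ref{Slow}) when the weights are positive and $\log w_t$ is $C_0/N$-Lipschitz on the intermediate levels.

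Much has been learned about such measures on large scales. Laws of large numbers and Gaussian fluctuations were obtained for one level in \cite{BGG,BoGG}, and for several levels in \cite{Hu,GoH,DK24}. Large deviations were studied in \cite{GuH24}, and edge universality in \cite{GuH19,HXX}. The question we consider concerns the smallest scale: what does the array look like near a point in the bulk, and does the answer depend on $W$?

For $\beta=2$ the Jack weights in (\ref{Model}) equal one, and the array is a lozenge tiling with the uniform Gibbs property. In this case the answer is a central result in the theory of random tilings. Sheffield \cite{She} proved that there is one ergodic Gibbs measure for each slope in the interior of the set of allowed slopes. Cohn, Kenyon and Propp \cite{CKP} predicted that local statistics are determined by the slope of the limit shape, and Aggarwal \cite{Agg} proved this for lozenge tilings of general domains. These works use determinantal formulas, monotonicity and cluster swapping, which are not available for (\ref{Model}) at general $\beta$.

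For $\beta\neq2$ we know of no bulk limit theorem for the two-dimensional array in the literature. The closest results concern other models. Najnudel and Vir\'ag \cite{NV} found the bulk limit of the continuous Hermite $\beta$-corners process. Its one-level marginal $\mathrm{Sine}_\beta$ has been characterized through free energy \cite{EHL}, DLR equations \cite{As,CL} and loop equations \cite{BH}, and it is tail trivial \cite{AS}. Giuliani, Mastropietro and Toninelli \cite{GMT} constructed and analyzed infinite-volume states for dimers with a weak finite-range interaction.

In this paper we extend Sheffield's uniqueness theorem for lozenge tilings to all $\beta>0$, and use it to prove bulk universality for the whole class (\ref{Model}).

\subsection{Main results}
We begin with the infinite-volume measures and then return to finite arrays. Throughout the paper $\alpha=1/\theta$.

\subsubsection{Gibbs measures}
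A {\em height function} is an integer-valued function $h$ on $\ZZ^2$, or on a product of two intervals in it, such that the quantities
\begin{equation}\label{Types}
1-h(a+1,t)+h(a,t),\qquad h(a+1,t+1)-h(a,t),\qquad h(a+1,t)-h(a+1,t+1)
\end{equation}
lie in $\{0,1\}$ whenever they are defined. They add up to one. We give the site $(a,t)$ the {\em type} $\omega(a,t)=0$, $1$ or $2$ according to which of them equals one; the types are the three lozenges. The set $\Omega\subset\{0,1,2\}^{\ZZ^2}$ of {\em tilings} is thus identified with the set of height functions on $\ZZ^2$ modulo constants. It is compact in the product topology, and $\tau_z$ denotes the shift by $z\in\ZZ^2$. A function on $\Omega$ is {\em local} if it depends on finitely many sites.

We call the sites of type $0$ vacant, and place at every other site $(a,t)$ a {\em walker} with label $h(a+1,t)$. Between times $t$ and $t+1$ a walker of type $1$ stays where it is, and a walker of type $2$ jumps one unit to the right. If $X_i(t)$ is the position of walker $i$, we set
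\[
x_i(t)=X_i(t)+(\alpha-1)i,\qquad\text{so that}\qquad x_{i+1}(t)-x_i(t)\in\alpha+\ZZ_{\ge0}.
\]
The interaction is the formal sum
\begin{equation}\label{Energy}
\En(\omega)=\sum_t\ \sum_{\substack{i\text{ jumps at time }t\\ j\text{ stays at time }t}}U\big(x_i(t)-x_j(t)\big),\qquad U(d)=\log\Big(1+\frac\alpha d\Big)-\alpha\log\Big(1+\frac1d\Big).
\end{equation}
Only $d\ge\alpha$ and $d\le-1-\alpha$ occur here, and $U(d)=O(d^{-2})$. A {\em flip} changes $h$ at one vertex, that is, it moves one walker at one time by one unit. If $\tilde\omega$ is obtained from $\omega$ by a flip, then $\En(\tilde\omega)-\En(\omega)$ is a uniformly convergent series, and so it is a bounded continuous function of $\omega$. We check in Lemma \ref{JackLemma} that (\ref{Energy}) is the interaction produced by the Jack weights.

\begin{definition}
A probability measure on $\Omega$ is a {\em Gibbs measure} if the following holds for every vertex $z$. Given $h$ on $\ZZ^2\setminus\{z\}$ modulo constants, the probabilities of two tilings $\tilde\omega,\omega$ related by the flip at $z$ have ratio $\exp(\En(\tilde\omega)-\En(\omega))$.
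\end{definition}

Two height functions that agree outside a finite set are joined by flips inside that set, so this is the usual DLR condition. The {\em slope} of a translation-invariant measure $\nu$ is the vector $p=(p_0,p_1,p_2)$ with $p_s=\nu(\omega(0,0)=s)$. A probability vector $p$ is {\em liquid} if its three entries are positive. The corresponding linear height profile is $l_p(a,t)=(p_1+p_2)a-p_2t$.

\begin{theorem}\label{Main1}
For every $\beta>0$ and every liquid slope $p$ there is exactly one ergodic translation-invariant Gibbs measure $\nu_p$ of slope $p$. It is an extreme point of the set of all Gibbs measures, and it depends continuously on $p$.
\end{theorem}

\begin{remark}
The proof also describes $\nu_p$. Its rows form a stationary Markov chain. The law of one row depends only on $\beta$ and $p_0$, and is an infinite-volume version of the discrete $\beta$-ensemble. The transition kernel is that of Lemma \ref{Kernel}, with
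\[
\varphi=\frac{\sin(\pi p_2/D)}{\sin(\pi p_1/D)},\qquad D=\theta p_0+p_1+p_2 .
\]
The assumption that $p$ is liquid cannot be dropped. For example, any stationary row that is repeated at all times defines a Gibbs measure with $p_2=0$.
\end{remark}

\subsubsection{Bulk universality}
An array $\bl$ defines a tiling $\omega_N$ of the strip $\ZZ\times\br{N_0,N}$ through $X_{-c}(t)=(\lambda^t)'_c-c$ for $c\ge1$, where $\lambda'$ is the conjugate partition. The vacant sites in row $t$ are the points $i-1-\lambda^t_i$, $i\ge1$, so up to a reflection they are the usual particles of the corners process. We extend $\omega_N$ to the plane by letting all walkers stay outside the strip.

Suppose that $N_0/N\to\mathsf t\in[0,1)$, and put $\mathcal D=\RR\times(\mathsf t,1)$. The height functions are uniformly Lipschitz and equal $-1$ for $a\ge N$. Thus every subsequence has a further subsequence along which the arrays can be realized on one probability space so that
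\begin{equation}\label{Shape}
N^{-1}h(\lfloor Nz\rfloor)\to\mathfrak h(z)\quad\text{almost surely, locally uniformly in $z\in\mathcal D$,}
\end{equation}
for a possibly random Lipschitz function $\mathfrak h$. The {\em liquid region} $\mathcal L$ is the set of $z\in\mathcal D$ at which $\mathfrak h$ is differentiable and $\nabla\mathfrak h(z)=\nabla l_{p}$ for a liquid slope $p=p(z)$.

\begin{theorem}\label{Main2}
Let $\beta>0$, and assume (\ref{Model}), (\ref{Slow}) and (\ref{Shape}). Let $F$ be a local function, and let $\mathcal U$ be a Borel set with compact closure in $\mathcal D$. Then
\begin{equation}\label{Quenched}
\int_{\mathcal U\cap\mathcal L}\Big(F(\tau_{\lfloor Nz\rfloor}\omega_N)-\nu_{p(z)}(F)\Big)dz\to0\quad\text{in probability.}
\end{equation}
If $\mathfrak h$ is deterministic, then in addition
\begin{equation}\label{Typical}
\int_{\mathcal U\cap\mathcal L}\Big|\EE\big[F(\tau_{\lfloor Nz\rfloor}\omega_N)\big]-\nu_{p(z)}(F)\Big|dz\to0.
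\end{equation}
\end{theorem}

\begin{remark}
Equation (\ref{Quenched}) gives the frequency of every finite pattern in a single sample. Equation (\ref{Typical}) involves no spatial averaging of the law: the distribution of the array around a lattice point is close to $\nu_{p(z)}$ for all but $o(N^2)$ of the points considered. We assume no analyticity of the weights, no one-cut condition and no regularity of $\mathfrak h$. For the $\beta$-Krawtchouk corners process, for instance, $\mathfrak h$ is deterministic and explicit by \cite{DK24}.
\end{remark}

\begin{remark}
We do not show that the exceptional set of points is empty, as \cite{Agg} does for uniform tilings. Gaussian free field fluctuations are not addressed here either.
\end{remark}

The main step in the proof is the following. In a finite window a Gibbs measure is a Doob transform of an explicit Markov chain, by a partition function about which nothing is known. We consider the factor by which this partition function changes when one walker is displaced by one unit. An exact identity, Lemma \ref{Transport}, shows that the displacement propagates through the rows as a random walk with an explicit invariant measure, and that the factor is a supermartingale along this walk. Concavity then forces the factor to be locally constant at most points. Consequently, the unknown partition functions contribute only two numbers to the local limit, and uniqueness reduces to two one-dimensional problems.

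Several ingredients have antecedents. The weights in Lemma \ref{Transport} resemble the probabilistic growth rules of Aigner and Frieden \cite{AF}. Lemma \ref{Rigid} uses an infinite-volume form of the Nekrasov equation of \cite{BGG}, with high moments as in \cite{BMP}. Section \ref{S3.2} applies the basic coupling \cite{Lig} to a reversible form of the Jack dynamics of \cite{GS}, together with an infrared argument of Mermin--Wagner type \cite{MW}. Lemma \ref{Kernel} uses the uniqueness criterion of \cite{LML}. The passage to finite domains follows the scheme of \cite{CKP,She}.

\subsection*{Outline}
Section \ref{S2} contains the algebraic identities. The two one-dimensional problems, for one row and for one step, are solved in Section \ref{S3}. Uniqueness and extremality are proved in Section \ref{S4}. In Section \ref{S5} we compute the free energy of large boxes and complete the proofs of Theorems \ref{Main1} and \ref{Main2}.

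\section{General setup and a transport identity}\label{S2}
This section collects the deterministic facts used later. Constants $C,c>0$ may depend on $\alpha$ and on the slope, and may change between lines.

\subsection{Preliminary computations}
Let $\WW_n$ be the set of $x\in\RR^n$ with $x_{i+1}-x_i\in\alpha+\ZZ_{\ge0}$ for all $i$, and let $\delta_k$ be the $k$-th unit vector. We say that $k$ is {\em free} in $x$ if $x+\delta_k\in\WW_n$. For $x\in\WW_n$, $I\subseteq\br{1,n}$ and $y=x+\mathbf 1_I$ put
\begin{equation}\label{ADef}
A(x,y)=\prod_{i\in I,\,j\notin I}\Big(1+\frac{\alpha}{x_i-x_j}\Big),
\end{equation}
and put $A(x,y)=0$ for all other $y$. The product vanishes if $y\notin\WW_n$, and otherwise
\begin{equation}\label{AU}
A(x,y)=\exp\Big(\sum_{i\in I,\,j\notin I}U(x_i-x_j)\Big)\prod_{i<j}\Big(\frac{y_j-y_i}{x_j-x_i}\Big)^{\alpha}.
\end{equation}

\begin{lemma}\label{JackLemma}
A flip $\omega\to\tilde\omega$ on a level $t\in\br{N_0+1,N-1}$ multiplies the product of Jack weights in (\ref{Model}) by $\exp(\En(\tilde\omega)-\En(\omega))$.
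\end{lemma}
\begin{proof}
Let $x,y\in\WW_n$ encode the first $n$ columns of $\mu$ and $\lambda$, where $n\ge\lambda_1$. By the Jack limit of \cite[VI, (6.13) and (6.24)]{Mac},
\[
J_{\lambda/\mu}(1)=\prod_{i<j,\ i\in I,\ j\notin I}\frac{(d_{ij}-\alpha)(d_{ij}+\alpha-1)}{d_{ij}(d_{ij}-1)},\qquad d_{ij}=x_j-x_i .
\]
Comparing pair by pair, we see that this equals $A(x,y)V(x)/V(y)$, where $V(x)=\prod_{i<j}\Gamma(d_{ij}+\alpha)/\Gamma(d_{ij})$. The factors $V$ and the last product in (\ref{AU}) telescope over the levels. It remains to let $n\to\infty$.
\end{proof}

Next, put $\kappa(d)=(1+\alpha/d)e^{-\alpha/d}$ and
\begin{equation}\label{Rates}
H_k(x)=\sum_{j\neq k}\frac{\alpha}{x_k-x_j},\qquad r_k^\pm(x)=\prod_{j\ne k}\Big(1\pm\frac{\alpha}{x_k-x_j}\Big)=e^{\pm H_k}\prod_{j\ne k}\kappa\big(\pm(x_k-x_j)\big).
\end{equation}
We have $\kappa(-\alpha)=0$, while $e^{-C/d^2}\le\kappa(d)\le1$ for all other differences $d$ that occur in $\WW_n$. Hence
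\begin{equation}\label{RateBounds}
c\,e^{H_k}\mathbf 1\{k\text{ is free}\}\le r_k^+\le e^{H_k},\qquad r_k^-\le e^{-H_k}.
\end{equation}
The following facts hold for all real configurations with spacings at least $\alpha$. The function $r_k^+$ is increasing, and $r_k^-$ is decreasing, in each $x_j$ with $j\ne k$. Moreover,
\begin{equation}\label{SumRules}
\sum_{k=1}^nr_k^\pm=n,\qquad\sum_{k=1}^nH_k^2=\sum_{j\ne k}\frac{\alpha^2}{(x_k-x_j)^2}\le Cn.
\end{equation}
The first identity is the coefficient of $1/z$ in $\prod_j(1\pm\frac{\alpha}{z-x_j})=1\pm\sum_k\frac{\alpha r_k^\pm}{z-x_k}$. In the second, the terms with three distinct indices cancel.

The discrete $\beta$-ensemble weight with parameter $\alpha$,
\[
\Pi(x)=\prod_{i<j}\frac{\Gamma(x_j-x_i+1)\Gamma(x_j-x_i+\alpha)}{\Gamma(x_j-x_i)\Gamma(x_j-x_i+1-\alpha)},
\]
satisfies
\begin{equation}\label{Reverse}
\Pi(x)A(x,y)=\Pi(y)A(-y,-x),\qquad\Pi(x)r_k^+(x)=\Pi(x+\delta_k)r_k^-(x+\delta_k).
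\end{equation}
Here $A(-y,-x)$ is given by (\ref{ADef}) with the same set $I$, and both identities are again checked pair by pair.

We also need a periodic version of $A$. Let $\mathsf L\ge x_n-x_1+\alpha$, and put
\[
A^{\rm per}(x,x+\mathbf 1_I)=\prod_{i\in I,\,j\notin I}\frac{\sin(\pi(x_i-x_j+\alpha)/\mathsf L)}{\sin(\pi(x_i-x_j)/\mathsf L)} .
\]
Applying the Macdonald difference operators \cite[VI.3]{Mac} to the constant function, with variables $e^{2\pi\ii x_j/\mathsf L}$ and parameter $e^{2\pi\ii\alpha/\mathsf L}$, gives
\begin{equation}\label{Periodic}
\sum_{I\subseteq\br{1,n}}\varphi^{|I|}A^{\rm per}(x,x+\mathbf 1_I)=\prod_{m=1}^n\Big(1+\varphi e^{\pi\ii\alpha(n+1-2m)/\mathsf L}\Big).
\end{equation}

\subsection{The transport identity}
Let $x$ and $y=x+\mathbf 1_I$ belong to $\WW_n$. For $k\in I$ and $j\notin I$ put
\[
g_k=\prod_{i\in I,\,i\ne k}\Big(1+\frac{\alpha}{x_k-x_i}\Big),\qquad f_j=\prod_{l\notin I,\,l\ne j}\Big(1+\frac{\alpha}{x_j-x_l}\Big).
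\]
We define a non-negative matrix $m=m(x,y)$ by
\begin{equation}\label{mDef}
m_{kj}=\frac{\alpha g_kf_j}{(x_k-x_j)(y_k-y_j)},\qquad m_{kk}=r_k^+(y),\qquad m_{jj}=r_j^+(x)\qquad(k\in I,\ j\notin I),
\end{equation}
with all other entries equal to zero.

\begin{lemma}\label{Transport}
For all $k$ and $j$ we have $\sum_jm_{kj}=r_k^+(x)$ and $\sum_km_{kj}=r_j^+(y)$. Moreover, if $k$ is free in $x$, then every function $Z$ satisfies
\begin{equation}\label{TransportEq}
r_k^+(x)\sum_{y}A(x+\delta_k,y)Z(y)=\sum_{y\in\WW_n}A(x,y)\sum_{j}m_{kj}(x,y)Z(y+\delta_j).
\end{equation}
\end{lemma}
\begin{proof}
Consider the partial fraction expansions
\[
f(z)=\prod_{j\notin I}\Big(1+\frac\alpha{z-x_j}\Big)=1+\sum_{j\notin I}\frac{\alpha f_j}{z-x_j},\qquad g(z)=\prod_{k\in I}\Big(1+\frac\alpha{z-x_k}\Big)=1+\sum_{k\in I}\frac{\alpha g_k}{z-x_k}.
\]
For $k\in I$ we have $r_k^+(x)=g_kf(x_k)$ and $r_k^+(y)=g_kf(x_k+1)$. For $j\notin I$ we have $r_j^+(x)=f_jg(x_j)$ and $r_j^+(y)=f_jg(x_j-1)$. Taking differences gives the row and column sums.

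Now fix a free $k$, and abbreviate $A_I(x)=A(x,x+\mathbf 1_I)$. For a set $J\not\ni k$ and $j\notin J\cup\{k\}$ put
\[
q(J,j)=\frac{\alpha}{(x_k-x_j)(x_k+1-x_j)}\prod_{i\in J,\ l\notin J\cup\{k\}}\Big(1+\frac\alpha{x_i-x_l}\Big)\prod_{l\notin J\cup\{k,j\}}\Big(1+\frac\alpha{x_j-x_l}\Big).
\]
Expanding $A_{J\cup\{k\}}$ and $A_J$ in partial fractions in the variable $x_k$, we obtain
\[
A_{J\cup\{k\}}(x+\delta_k)=A_{J\cup\{k\}}(x)-\sum_{j\notin J\cup\{k\}}q(J,j),\qquad A_J(x+\delta_k)=A_J(x)+\sum_{j\in J}q(J\setminus\{j\},j).
\]
If $I=J\cup\{k\}$ and $y=x+\mathbf 1_I\in\WW_n$, then $r_k^+(x)q(J,j)=A_I(x)m_{kj}$. If $y\notin\WW_n$, then $q(J,j)=0$, because $k$ is free. Since $x+\delta_k+\mathbf 1_{J\cup\{j\}}=y+\delta_j$, substituting the last display into the left side of (\ref{TransportEq}) and using the row sums gives the right side.
\end{proof}

\subsection{Extension of height functions}\label{S2.3}
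Put $\mathrm{dist}(a,t)=\max(0,a,a-t)$. On a product of two intervals, the height functions are precisely the integer functions with $h(w)-h(z)\le\mathrm{dist}(w-z)$ for all $w,z$. A function that satisfies these inequalities on an arbitrary set extends to $\ZZ^2$ by the formula $w\mapsto\min_z(h(z)+\mathrm{dist}(w-z))$. For liquid $p$ we have $\mathrm{dist}(z)-l_p(z)\ge c|z|$, and this has two consequences.

\begin{itemize}
\item[(E1)] Suppose that two height functions are within $K$ of $l_p$ on two sets whose distance exceeds $CK$. Then some height function agrees with each of them on the corresponding set.
\item[(E2)] Suppose that $h(z)=l_p(z)+o(|z|)$ on $\ZZ^2$. Let $h'$ be a height function on a set of consecutive rows that differs from $h$ at a single vertex $z_0$. Then $h'$ has an extension to $\ZZ^2$ that differs from $h$ at finitely many vertices.
\end{itemize}
In (E2) one takes $\min(h(z),h'(z_0)+\mathrm{dist}(z-z_0))$ if $h'(z_0)<h(z_0)$, and the symmetric expression otherwise.

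We use two standard facts. Under an ergodic measure of slope $p$ one has $h(z)-h(0)=l_p(z)+o(|z|)$ almost surely, by the ergodic theorem and the Lipschitz property. Also, the ergodic components of a translation-invariant Gibbs measure are Gibbs measures, because flips do not change the frequencies of patterns; see \cite{Geo,She}.

\section{One row and one step}\label{S3}
In this section we fix $\rho\in(0,1/\alpha)$ and put $\psi=\pi\alpha\rho\in(0,\pi)$. We show that certain local equations determine the law of a row, and the law of the next row given the present one.

A {\em row} is a sequence $x=(x_i)_{i\in\ZZ}$ with gaps in $\alpha+\ZZ_{\ge0}$, considered up to translation. A {\em marked row} is a row together with real numbers $(H_k)_{k\in\ZZ}$ of the form
\begin{equation}\label{Marks}
H_k=\lim_{J\to\infty}\Big(c_J+\sum_{|j|\le J,\,j\ne k}\frac{\alpha}{x_k-x_j}\Big),
\end{equation}
where the real constants $c_J$ do not depend on $k$. We define $r_k^\pm$ by the last expression in (\ref{Rates}), so that (\ref{RateBounds}) remains valid. The marks of $x+\delta_k$ are defined with the same constants $c_J$.

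\begin{definition}
A {\em row state} of density $\rho$ is a law on marked rows that is invariant under the shift of labels, under which $x_i/i\to1/\rho$ almost surely as $|i|\to\infty$, and which satisfies
\begin{equation}\label{DB}
\EE\big[r_k^+(x)G(x+\delta_k)\big]=\EE\big[r_k^-(x)G(x)\big]
\end{equation}
for all $k$ and all measurable functions $G\ge0$ of the marked row.
\end{definition}

\subsection{Rigidity}

\begin{lemma}\label{Moments}
Under a row state, $\EE e^{m|H_0|}<\infty$ for every $m$.
\end{lemma}
\begin{proof}
Equation (\ref{Marks}) gives three deterministic facts. First, $H_{k-1}\ge H_k-2$. Second, if $k$ is not free, then $H_{k+1}-H_k\ge2-2\sum_{m\ge1}\frac1{m(m+1)}=0$. Third, moving walker $k$ to the right changes $H_k$ by at most $C$ and increases all other marks.

Let $q_k(s)$ be the probability that $H_0>s$ and that $k$ is the smallest free index in $\ZZ_{\ge0}$. On this event $H_k>s$. Apply (\ref{DB}) with $G$ the indicator of the image of the event under $x\mapsto x+\delta_k$. By (\ref{RateBounds}) and the three facts,
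\[
q_0(s)\le Ce^{-2s}q_0(s-C),\qquad q_k(s)\le Ce^{-2s}q_{k-1}(s)\quad(k\ge1).
\]
In the first inequality we used that walker $-1$ is free after the move. Iterating, we obtain $\PP(H_0>s)\le Ce^{-cs^2}$ for $s>0$. The reflection $x_i\mapsto-x_{-i}$ maps row states to row states and gives the lower tail.
\end{proof}

\begin{lemma}\label{Rigid}
Consider a row state, with $x_0=0$. For every $\varepsilon>0$, the variable $\sup_j|x_j-j/\rho|/(1+|j|)^{\varepsilon}$ has finite moments of all orders. Almost surely, (\ref{Marks}) holds with $c_J=0$.
\end{lemma}
\begin{proof}
We write $s=\Im z\ge1$. The notation $X(z)\prec f(s)$ means that $\|X(z)\|_{L^m}\le C_{m,\varepsilon}(2+|z|)^\varepsilon f(s)$ for all $m$ and $\varepsilon>0$. Define
\[
H(z)=\lim_{J\to\infty}\Big(c_J+\sum_{|j|\le J}\frac\alpha{z-x_j}\Big),\qquad Y^\pm(z)=\lim_{J\to\infty}e^{\pm c_J}\prod_{|j|\le J}\Big(1\pm\frac\alpha{z-x_j}\Big).
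\]
Since $\sum_j|z-x_j|^{-2}\le C/s$, we have $H'(z)=O(1/s)$, and $Y^\pm(z)=e^{\pm H(z)+O(1/s)}$ for large $s$. The density assumption gives $\Im H(\ii s)\to-\psi$ and $sH'(\ii s)\to0$ as $s\to\infty$.

\step1 We first bound $Y^\pm$. The meromorphic functions $\mp Y^\pm$ preserve the upper half-plane, and $|Y^\pm(\ii s)|=s^{o(1)}$. Their Herglotz representations therefore read
\[
\mp\Im Y^\pm(z)=\sum_kr_k^\pm K(x_k),\qquad K(u)=\frac{\alpha s}{|z-u|^2}.
\]
By Lemma \ref{Moments}, $\sup_kr_k^\pm(1+|k|)^{-\varepsilon}$ has all moments. As $|x_k|\ge\alpha|k|$, it follows that $\Im Y^\pm\prec1$. We also have $|(Y^\pm)'|\le|\Im Y^\pm|/s$ and $|Y^\pm(\ii)|\le Ce^{|H_0|}$. Integrating from $\ii$ to $z$ along a path of hyperbolic length $O(\log(2+|z|))$ gives $Y^\pm\prec1$.

\step2 We next use the Nekrasov observable $\Xi(z)=Y^+(z-1)+Y^-(z)$. Put
\[
S=-\Im\Xi(z)=\sum_k\big(r_k^+K(x_k+1)-r_k^-K(x_k)\big).
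\]
Applying (\ref{DB}) to each $k\neq0$, we get
\[
\EE[SG]=\EE\big[\big(r_0^+K(1)-r_0^-K(0)\big)G\big]-\sum_{k\ne0}\EE\big[r_k^+K(x_k+1)\big(G(x+\delta_k)-G(x)\big)\big].
\]
Moving one walker multiplies $Y^\pm$ by $1+O(s^{-2})$. Taking $G=S^{2m-1}$ and using H\"older's inequality, we obtain
\[
\|S\|_{2m}^{2m}\le C_{m,\varepsilon}(2+|z|)^\varepsilon\Big(s^{-1}\|S\|_{2m}^{2m-1}+s^{-2}\|S\|_{2m}^{2m-2}+s^{-2(2m-1)}\Big).
\]
Thus $\Im\Xi\prec s^{-1}$, and Cauchy's estimate gives $\Xi'\prec s^{-2}$ for $s\ge2$. Consequently, there is a real random variable $\Xi_\infty$ with $\Xi-\Xi_\infty\prec s^{-1}$. Hence $2\cosh H-\Xi_\infty\prec s^{-1}$ for large $s$.

\step3 Since $\Xi_\infty$ is real and $\Im H(\ii s)\to-\psi\in(-\pi,0)$, we have $\Re H(\ii s)\to0$ in probability and $\Xi_\infty=2\cos\psi$. Deterministically, $-\pi-\alpha/s\le\Im H\le0$. On this strip $|\cosh H-\cos\psi|\ge c|H+\ii\psi|$ once $s$ is at least some constant $s_0$. Therefore
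\[
H(z)+\ii\psi\prec s^{-1}\qquad(s\ge s_0).
\]
For $a>0$, the integral of $H+\ii\psi$ from $\ii s_0$ to $a+\ii s_0$ has imaginary part
\[
\pi\alpha\big(\rho a-\#\{j:0<x_j\le a\}\big)+O(\log(2+a)).
\]
Replacing the segment by the other three sides of the square above it, we see that every $L^m$ norm of this quantity is $O((2+a)^\varepsilon)$. The same holds to the left of the origin. A union bound over integers $a$ proves the first assertion.

It follows that the symmetric sums $\sum_{|j|\le J}\alpha/(z-x_j)$ converge, and that the real part of their limit at $z=\ii s$ tends to zero as $s\to\infty$. Since $\Re H(\ii s)\to0$ as well, $c_J\to0$.
\end{proof}

From now on we regard the marks of a row state as functions of the row.

\subsection{Uniqueness of row states}\label{S3.2}
Let $x,x'$ be jointly defined random rows whose laws are row states of density $\rho$, positioned so that $\eta_i=x_i-x_i'\in\ZZ$. We write $r_i^\pm$ and $r_i'^\pm$ for their rates. Freeze the walkers outside $\br{1,n}$, and let the others evolve as follows. For each $i$ and each sign, $x_i$ and $x_i'$ move together by $\pm1$ at rate $\min(r_i^\pm,r_i'^\pm)$, and the one with the larger rate moves alone at rate $|r_i^\pm-r_i'^\pm|$. We denote the generator by $\mathcal G$.

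Given the frozen walkers this is a finite Markov chain, and by (\ref{DB}) it preserves the law of each row. The Ces\`aro limit of its laws is a stationary coupling $\Gamma_n$. Shift the labels by a uniform element of $\br{1,n}$, and let $\Gamma$ be a subsequential limit of the joint law of the two gap sequences. Then $\Gamma$ is a shift-invariant coupling of the two row states, and
\begin{equation}\label{Inv}
\EE_\Gamma[\mathcal GF]=0\quad\text{for every bounded function $F$ of finitely many gaps.}
\end{equation}
Indeed, the marginals are fixed, so an integrable function of one row can be approximated in $L^1$ by bounded local functions, uniformly over all couplings. Under $\Gamma$ the sequence $\eta$ is defined up to an additive constant.

\begin{lemma}\label{TwoLevel}
If $|\eta_i-\eta_j|\le1$ for all $i,j$ almost surely under $\Gamma$, then $\eta$ is almost surely constant.
\end{lemma}
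\begin{proof}
Normalize $\min_i\eta_i=0$, so that $\eta$ is a stationary sequence of zeros and ones. Put
\[
b_i=(r_i^+-r_i'^+)-(r_i^--r_i'^-),\qquad D_i=|r_i^+-r_i'^+|+|r_i^--r_i'^-|.
\]
Monotonicity of the rates gives $b_i=(1-2\eta_i)D_i$, and (\ref{DB}) with $G=1$ gives $\EE b_0=0$. Hence $\EE[\eta_0b_0]=-\EE D_0/2$. For $m\ne0$, equation (\ref{Inv}) with $F=\min((\eta_m-\eta_0)^2,4)$ reads $\EE[(\eta_m-\eta_0)(b_m-b_0)]+\EE D_0=0$, which simplifies to $\EE[(\eta_m+\eta_{-m})b_0]=0$. Thus, if $\gamma$ is an even summable sequence and $\zeta=\gamma*\eta$, then
\begin{equation}\label{MW1}
\EE[\zeta_0b_0]=-\gamma(0)\,\EE D_0/2.
\end{equation}

We now write $b$ as a divergence. For $j\ne i$ let $c_{ij}=\int_0^1\partial_j(r_i^+-r_i^-)(x'+s\eta)ds$. Then
\[
0\le c_{ij}\le Ce^{|H_i(x')|}(i-j)^{-2},\qquad b_i=\sum_{j\ne i}c_{ij}(\eta_j-\eta_i).
\]
For a finite system, (\ref{SumRules}) and translation invariance give $\sum_{j\ne i}c_{ji}=\sum_{j\ne i}c_{ij}$. By Fatou's lemma, the left side is at most the right side in the infinite system. The two sides have the same expectation by stationarity, so they are equal. Therefore $b_i=\sum_{j\ne i}\mathcal J_{ij}$, where $\mathcal J_{ij}=c_{ij}\eta_j-c_{ji}\eta_i$ is antisymmetric. By Lemma \ref{Moments}, $\|\mathcal J_{0j}\|_2\le Cj^{-2}$. Now (\ref{MW1}) yields
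\[
\gamma(0)\,\EE D_0=\sum_{j\ne0}\EE\big[\mathcal J_{0j}(\zeta_j-\zeta_0)\big]\le C\sum_{j\ne0}j^{-2}\|\zeta_j-\zeta_0\|_2 .
\]

For small $\delta$, choose $\gamma$ so that its Fourier transform is smooth, is supported on $\delta^2\le|\xi|\le\delta$ and lies between $0$ and $1/|\xi|$, and so that $\gamma(0)\ge c\log(1/\delta)$. If $\mathfrak s$ is the spectral measure of $\eta$, then
\[
\|\zeta_j-\zeta_0\|_2\le\min(|j|,2\delta^{-2})\,\mathfrak s(\{0<|\xi|\le\delta\})^{1/2}.
\]
The sum over $j$ contributes a factor $O(\log(1/\delta))$. Hence $\EE D_0\le C\mathfrak s(\{0<|\xi|\le\delta\})^{1/2}$, which tends to zero with $\delta$. So all $D_i$ vanish. On the other hand, $\eta_i=0$ and $\eta_{i+1}=1$ would give $r_i^+>r_i'^+$. Thus $\eta$ is monotone, and by stationarity it is constant.
\end{proof}

\begin{proposition}\label{RowUnique}
There is at most one row state $\mu_\rho$ of density $\rho$, and it is ergodic under the shift of labels.
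\end{proposition}
\begin{proof}
Start the above construction from independent samples of two row states, with $x_0=x_0'=0$. For uniqueness it is enough to verify the hypothesis of Lemma \ref{TwoLevel}.

\step1 We begin with a deterministic inequality. Suppose that $x,x'$ are real sequences with spacings at least $\alpha$ that agree outside $\br{1,n}$, that $\eta$ is integer-valued, and that the symmetric sums defining their marks converge. For $l\in\ZZ$ put $z^l=\max(x,x'+l)$ and
\[
\chi_i^l=r_i^+(z^l)-\max\big(r_i^+\mathbf 1\{\eta_i\ge l\},\ r_i'^+\mathbf 1\{\eta_i\le l\}\big).
\]
By monotonicity, $\chi_i^l\ge0$. For $l\ge0$, the moves to the right contribute to $\mathcal G\sum_{i=1}^n(\eta_i-l)_+$ the amount
\[
\sum_{i=1}^n\big(r_i^+(z^l)-r_i'^+\big)-\sum_{i=1}^n\chi_i^l .
\]
The first sum is non-positive. Indeed, in the system truncated to $|j|\le J$ the sum over all indices vanishes by (\ref{SumRules}). The terms outside $\br{1,n}$ are non-negative, because $z^l\ge x'+l$ with equality there.

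Now write $\eta^2=|\eta|+2\sum_{l\ge1}((\eta-l)_++(-\eta-l)_+)$. We exchange $x$ and $x'$ to treat the negative parts, and reflect to treat the moves to the left. This gives
\begin{equation}\label{Dissip1D}
\mathcal G\sum_{i=1}^n\eta_i^2\le-\sum_{l\in\ZZ}\sum_{i=1}^n\chi_i^l .
\end{equation}

Suppose that $1\le j'<j\le n$ and $\eta_{j'}\ge\eta_j+2$, and take $l=\eta_{j'}-1$. Then $z^l_{j'}=x_{j'}>x'_{j'}+l$ and $z^l_j>x_j$. In particular, $z^l_{i+1}-z^l_i>\alpha$ for some $i\in\br{j',j-1}$. In the products defining $\chi_i^l$, separate the factors indexed by $\br{j',j}$ from the others. The product of the former is strictly larger for $z^l$, and the product of the latter is at least as large. Hence
\begin{equation}\label{Strict}
\chi_i^l\ge c'\min\big(e^{H_i(x)},e^{H_i(x')}\big),
\end{equation}
where $c'>0$ depends only on the gaps of $x$ and $x'$ between $j'$ and $j$. The case $\eta_j\ge\eta_{j'}+2$ is symmetric.

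\step2 Under $\Gamma_n$ the two rows do not agree outside the window, and we estimate the resulting error. Fix a small $\varepsilon$. By Lemma \ref{Rigid}, both rows satisfy $|x_j-j/\rho|\le n^\varepsilon(1+|j|)^\varepsilon$ for all $j$, except on an event of superpolynomially small probability. When this holds, replace the frozen walkers of both rows by $j/\rho-2n^{2\varepsilon}$ for $j\le0$ and by $j/\rho+2n^{2\varepsilon}$ for $j>n$.

Put $\dd_i=\min(i,n+1-i)$. For $i\in\br{1,n}$ the replacement changes $H_i$ by at most
\[
C\sum_{m\ge\dd_i}\min\Big(\frac1m,\frac{n^{2\varepsilon}(1+m/n)^\varepsilon}{m^2}\Big)\le C\log\Big(1+\frac{n^{2\varepsilon}}{\dd_i}\Big).
\]
The same bound holds for the logarithms of the non-zero rates when $\dd_i\ge2$. Thus every rate changes by at most $Ce^{|H_i|}n^{C\varepsilon}/\dd_i$, where for $\dd_i=1$ we use the upper bounds in (\ref{RateBounds}).

We have $\EE_{\Gamma_n}[\mathcal G\sum_i\eta_i^2]=0$, and the exceptional event contributes $o(1)$ to this expectation by the Cauchy--Schwarz inequality. Off that event $|\eta_i|\le4n^{2\varepsilon}$. By Lemma \ref{Moments} and (\ref{Dissip1D}), the expectation of $\sum_{l,i}\chi_i^l$ for the modified rows is therefore $O(n^{C\varepsilon})=o(n)$. The modified marks differ from the original ones by $O(1)$ when $\dd_i\ge\sqrt n$, and so they are tight. Hence (\ref{Strict}) shows that every finite pattern of gaps with $|\eta_j-\eta_{j'}|\ge2$ has $\Gamma$-probability zero. This proves uniqueness.

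Finally, a shift-invariant event has a version that is unaffected by moving finitely many walkers. Conditioning on it gives another row state, so the event is trivial.
\end{proof}

\subsection{The transition kernel}
Given a marked row $x$ and $\varphi>0$, assign to a set $I\subseteq\ZZ$ of jumping walkers the formal weight
\begin{equation}\label{StepWeight}
\prod_{k\in I}\varphi e^{H_k}\prod_{i\in I,\,j\notin I}\kappa(x_i-x_j).
\end{equation}
For a finite row this is $\varphi^{|I|}A(x,x+\mathbf 1_I)$. A {\em step law} for $(x,\varphi)$ is a probability measure on the sets $I$ for which $x+\mathbf 1_I$ is a row, whose single-site conditional probabilities are those prescribed by (\ref{StepWeight}). Its conditional probabilities in finite windows are then prescribed as well.

\begin{lemma}\label{Kernel}
Let $x$ have law $\mu_\rho$, and fix $\varphi>0$. Almost surely there is a unique step law $Q_\varphi(x,\cdot)$ for $(x,\varphi)$, and
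\begin{equation}\label{JumpDensity}
\EE\,Q_\varphi(x,\{0\in I\})=\psi^{-1}\arg\big(1+\varphi e^{\ii\psi}\big).
\end{equation}
\end{lemma}
\begin{proof}
Since $0\le\kappa\le1$, the weights (\ref{StepWeight}) are ferromagnetic. The zero factors couple only walkers with no vacant site between them, and the remaining interaction is summable. By Holley's inequality, applied in windows that end at vacant sites, there are a largest and a smallest step law $Q^\pm(x,\cdot)$. Both are covariant under shifts. It suffices to prove (\ref{JumpDensity}) for each of them.

Let $V=\br{a,b}$ be the largest interval in $\br{1,n}$ such that $a-1$ and $b$ are free. Extend $(x_i)_{i\in V}$ periodically with period $\mathsf L=x_{b+1}-x_a$, and let $H_k^{\rm per}$ be the marks of the periodic row, with $c_J=0$. By Euler's product for the sine,
\[
A^{\rm per}(x,x+\mathbf 1_I)=\prod_{k\in I}e^{H_k^{\rm per}}\prod_{i\in I,\,j\in V\setminus I}\ \prod_{m\in\ZZ}\kappa(x_i-x_j+m\mathsf L)\qquad(I\subseteq V).
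\]
Pair the terms $j=k\pm m$ in (\ref{Marks}). Lemma \ref{Rigid} then gives $H_k^{\rm per}-H_k=O(n^\varepsilon/\min(k-a+1,b+1-k))$ almost surely. The factors with $m\ne0$ contribute $e^{O(\log n)}$, and so does the interaction of $V$ with its complement in (\ref{StepWeight}).

By (\ref{Periodic}), the partition function $Z_V$ of (\ref{StepWeight}) in $V$ therefore satisfies
\[
\frac1n\log Z_V(\varphi)\to\frac1{2\psi}\int_{-\psi}^{\psi}\log|1+\varphi e^{\ii s}|\,ds
\]
for every $\varphi$, uniformly in the boundary condition. The left side is convex in $\log\varphi$. The right side is differentiable in $\log\varphi$, and its derivative is the right side of (\ref{JumpDensity}). Hence the expected fraction of jumping walkers in $V$ converges to this value under any step law. By stationarity, (\ref{JumpDensity}) holds for $Q^\pm$.
\end{proof}

\section{Classification of Gibbs measures}\label{S4}
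Throughout this section $\nu$ is an ergodic translation-invariant Gibbs measure with liquid slope $p$. We show that it satisfies the equations of Section \ref{S3}, and deduce that it is unique and extremal.

\subsection{Setup}\label{S4.1}
Let $\bP$ be $\nu$ conditioned on having a walker at the origin, to which we give the label $0$. Moving the origin to the next walker in the row, or one step along the path of its walker, is a bijection between the occupied sites. Hence $\bP$ is invariant and ergodic under the shifts of $(i,t)$ in the array $x_i(t)$. Almost surely $x_i(t)/i\to1/\rho$, where
\[
1/\rho=\alpha+p_0/(p_1+p_2)>\alpha .
\]

A {\em modification} $T$ adds fixed integers to finitely many of the $x_i(t)$. If $\mathcal C$ is a cylinder event on which the result is a tiling, then the Gibbs property gives
\begin{equation}\label{Quasi}
\bP(\omega\in\mathcal C,\ T\omega\in\cdot\,)\le C_T\,\bP(\cdot).
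\end{equation}
By (E2), the event that a given walker can be moved by $\pm1$ within its row is almost surely covered by countably many such cylinders, on each of which a modification performs this move and changes nothing else in that row. If the move is compatible with the preceding row, the modification can be chosen to fix all earlier rows.

Almost surely, every row contains both a jumping and a staying walker. Indeed, suppose that with positive probability all walkers in a row jump. Cancelling the jump of a walker that has a vacant site behind it, and using (\ref{Quasi}), we find that with positive probability exactly one walker in the row stays. This contradicts stationarity. The other case is similar. By stationarity again, both types occur with positive density in every row.

\subsection{The local equations}

\begin{proposition}\label{Local}
On an extension of $(\Omega,\bP)$ there exist a random variable $\varphi\in(0,\infty)$, independent of $\omega$, and marks $(H_k)$ for the row $x=x(0)$, such that the marked row is a row state of density $\rho$. Moreover, the following hold for every bounded measurable function $\Psi\ge0$ on $\Omega$ that is invariant under flips.
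\begin{itemize}
\item[(i)] For $k\ne0$ and measurable $G\ge0$, we have $\bE[\Psi r_k^+(x)G(x+\delta_k)]=\bE[\Psi r_k^-(x)G(x)]$.
\item[(ii)] Under $\Psi\cdot\bP$, given $\varphi$, the marks and the rows $x(t)$ with $t\le0$, the set of walkers that jump at time $0$ is distributed according to a step law for $(x,\varphi)$.
\end{itemize}
\end{proposition}

\begin{proof}
The argument has four steps.

\step1 Fix $n$, and condition on all $x_i(t)$ with $i\notin\br{1,n}$ or $t\notin\br{1,n-1}$. We call these data the {\em exterior}, and write $P$ for the conditional law. By (\ref{AU}), the rows $x^t=(x_1(t),\dots,x_n(t))\in\WW_n$ have law proportional to
\[
\prod_{t=0}^{n-1}A(x^t,x^{t+1})B_t(x^t,x^{t+1}),
\]
where $B_t$ contains the interaction with the exterior walkers and the condition of avoiding them. Put $\dd_k=\min(k,n+1-k)$. Since $U(d)=O(d^{-2})$, whenever $B_t(x,y)>0$ and $m_{kj}(x,y)>0$ we have
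\begin{equation}\label{BRatio}
\min\Big(1,\Big|\log\frac{B_t(x+\delta_k,y+\delta_j)}{B_t(x,y)}\Big|\Big)\le\frac C{\dd_k}+\frac C{\dd_j}.
\end{equation}

Let $Z_n^+$ and $Z_0^-$ be the indicators of the last and the first row, and define
\[
Z_t^+(x)=\sum_yA(x,y)B_t(x,y)Z_{t+1}^+(y),\qquad Z_{t+1}^-(y)=\sum_xA(-y,-x)B_t(x,y)Z_t^-(x).
\]
Under $P$ the rows form a Markov chain. By (\ref{Reverse}),
\begin{equation}\label{Doob}
P(x^t=x)\propto Z_t^-(x)\Pi(x)Z_t^+(x),\qquad P(x^{t+1}=y\mid x^t=x)=A(x,y)B_t(x,y)\frac{Z_{t+1}^+(y)}{Z_t^+(x)} .
\end{equation}
Whenever the displaced rows belong to $\WW_n$, we put
\[
u_k(t)=\frac{Z_t^+(x^t+\delta_k)}{Z_t^+(x^t)},\qquad v_k(t)=\frac{Z_t^-(x^t-\delta_k)}{Z_t^-(x^t)} .
\]
Until we pass to the limit in Step 4, the quantities $H_k$, $r_k^\pm$ and $m_{kj}$ refer to these $n$ walkers.

\step2 Let $\Phi(s)=s/(1+s)$. We claim that
\begin{equation}\label{Dissip}
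\sum_{t=0}^{n-1}\bE\sum_{k,j}m_{kj}(x^t,x^{t+1})\Big(\Phi(u_k(t))-\Phi(u_j(t+1))\Big)^2=o(n^2).
\end{equation}
Let $s_{kj}$ be $u_j(t+1)$ multiplied by the ratio appearing in (\ref{BRatio}). Apply (\ref{TransportEq}) to the function $B_t(x+\delta_k,\cdot)Z_{t+1}^+$, and discard the terms whose conditional probability is zero. For free $k$ we get
\[
u_k(t)\ge\EE_P\Big[\sum_j\frac{m_{kj}}{r_k^+(x^t)}\,s_{kj}\ \Big|\ x^t\Big].
\]
The weights $m_{kj}/r_k^+$ add up to one. Moreover,
\[
\Phi(u)+\Phi'(u)(s-u)-\Phi(s)=\frac{(s-u)^2}{(1+u)^2(1+s)}\ge(\Phi(s)-\Phi(u))^2 .
\]
It follows that
\[
r_k^+(x^t)\Phi(u_k(t))\ge\EE_P\Big[\sum_jm_{kj}\Big(\Phi(s_{kj})+\big(\Phi(s_{kj})-\Phi(u_k(t))\big)^2\Big)\ \Big|\ x^t\Big].
\]
The difference $|\Phi(s_{kj})-\Phi(u_j(t+1))|$ is at most the left side of (\ref{BRatio}). We sum over $k$ and use the row and column sums in Lemma \ref{Transport}. With $\mathcal I_t=\bE\sum_kr_k^+(x^t)\Phi(u_k(t))$, the $t$-th term of (\ref{Dissip}) is then at most
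\[
\mathcal I_t-\mathcal I_{t+1}+C\,\bE\sum_k\frac{r_k^+(x^t)+r_k^+(x^{t+1})}{\dd_k}.
\]
By (\ref{SumRules}) we have $0\le\mathcal I_t\le n$, so the differences $\mathcal I_t-\mathcal I_{t+1}$ add up to at most $n$.

By stationarity in $t$, it remains to show that $\bE\sum_kr_k^+(x^0)/\dd_k=o(n)$. For fixed $K$, the indices with $\dd_k>K$ contribute at most $n/K$. For each of the other $2K$ indices,
\[
\log r_k^+\le\sum_{m=1}^n\frac{\alpha}{x_k(0)-x_{k-m}(0)}=(\alpha\rho+o(1))\log n\quad\text{in probability.}
\]
As $\alpha\rho<1$ and $r_k^+\le n$, these indices contribute $o(n)$. This proves (\ref{Dissip}). The symmetry $(x,y)\mapsto(-y,-x)$ exchanges $Z^+$ and $Z^-$, and gives the analogous estimate for $v_k(t)$.

\step3 Move the origin of the indices $(i,t)$ to an independent uniform point of the window. The recentered tiling still has law $\bP$. Let $k_*$ be the smallest free index in $\ZZ_{\ge0}$ for row $0$, and put $u=u_{k_*}(0)$ and $v=v_{k_*+1}(0)$. These are functions of the exterior and of row $0$. We claim that, as $n\to\infty$:
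\begin{itemize}
\item[(a)] the variables $\log u$, $\log v$ and $H_k(x^0)$ are tight, for each fixed $k$;
\item[(b)] for fixed $(k,t)$, we have $u_k(t)/u\to1$ and $v_k(t)/v\to1$ in probability, on the events where these ratios are defined;
\item[(c)] for $T$ and $\mathcal C$ as in (\ref{Quasi}), we have $u(T\omega)/u(\omega)\to1$ and $v(T\omega)/v(\omega)\to1$ in probability on $\mathcal C$.
\end{itemize}
By symmetry it suffices to consider $u$.

Tightness of $H_k$ follows from the second formula in (\ref{SumRules}). That formula also applies to the jumping walkers alone, and to the staying walkers alone. By (\ref{RateBounds}) and (\ref{mDef}), for fixed $k,j,t$ the variable $1/m_{kj}(x^t,x^{t+1})$ is therefore tight on the event $m_{kj}>0$. Hence (\ref{Dissip}) shows that $\Phi(u_k(t))-\Phi(u_j(t+1))\to0$ in probability on this event.

Consider the graph that joins $(k,t)$ to $(j,t+1)$ when $m_{kj}>0$. Every jumping walker that is free at time $t$ is joined to every staying walker that is free at time $t+1$. Both kinds exist, by Section \ref{S4.1}. A staying walker that is free at time $t$ is free at time $t+1$, and a jumping walker that is free at time $t+1$ is free at time $t$. In both cases the walker is joined to itself. Thus all free $(k,t)$ lie in one connected component, and $\Phi(u_k(t))-\Phi(u)\to0$ in probability for each of them.

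To obtain (a) and (b), it now suffices to show that $\log u_k(1)$ is tight on the event that walker $k$ stays at time $0$ and is free at time $1$. Write $x=x^0$ and $y=x^1$. By (\ref{Doob}) and (\ref{BRatio}),
\begin{equation}\label{StepRatio}
\frac{P(x^1=y+\delta_k\mid x^0=x)}{P(x^1=y\mid x^0=x)}=(1+o(1))\,u_k(1)\,e^{H_k(x)}\,\frac{\prod_{j\notin I,\,j\neq k}\kappa(x_k-x_j)}{\prod_{i\in I}\kappa(x_i-x_k)},
\end{equation}
and the last fraction lies between two positive constants. The left side is a likelihood ratio, so it exceeds $K$ with probability at most $1/K$. The same is true of the ratio for the move $y\mapsto y-\delta_k$. Let $T$ be a modification that fixes row $0$ and changes row $1$ to $y+\delta_k$. Applying the latter bound at $T\omega$ and using (\ref{Quasi}), we see that on $\mathcal C$ the left side of (\ref{StepRatio}) is below $1/K$ with probability at most $C_T/K+o(1)$. This gives the tightness.

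For (c), choose a row $t$ that $T$ does not change. Then $u_k(t)$ is the same for $\omega$ and $T\omega$. By (\ref{Quasi}), statement (b) applies to both tilings.

\step4 Put $\varphi=\sqrt{uv}$ and $\tilde H_k=H_k(x^0)+\frac12\log(u/v)$. By (a), the triple $(\omega,\varphi,\tilde H)$ converges in law along a subsequence, and this defines the extension. The limit of $\tilde H$ is a system of marks for row $0$. By (b), the marked row is shift-invariant, and the law of $(\omega,\varphi)$ is invariant under the shifts of $\omega$ with $\varphi$ held fixed. Since $\bP$ is ergodic, $\varphi$ is independent of $\omega$.

Let $\varrho(x)=P(x^0=x+\delta_k)/P(x^0=x)$. For every bounded function $G$ of the exterior and of row $0$, we have the exact identity
\begin{equation}\label{Barker}
\EE_P\Big[\frac{\varrho(x)}{1+\varrho(x)}\,G(x+\delta_k)\Big]=\EE_P\Big[\frac{1}{1+\varrho(x-\delta_k)}\,G(x)\Big],
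\end{equation}
where a term is zero if the displaced row has probability zero. By (\ref{Doob}) and (\ref{Reverse}),
\[
\varrho(x)=\frac{r_k^+(x)}{r_k^-(x+\delta_k)}\cdot\frac{u_k(0)\big|_{x}}{v_k(0)\big|_{x+\delta_k}} .
\]
We use (b), (c) and (\ref{Quasi}) for modifications that perform the moves $x\mapsto x\pm\delta_k$. They show that on both sides of (\ref{Barker}) the last fraction can be replaced by $u/v$, and that $u$ and $v$ can be treated as unchanged by the move. The factor $u/v$ is exactly what one gets by replacing $H$ with $\tilde H$ in the two rates.

Take $G$ to be a bounded continuous function of finitely many gaps and marks. In the limit, (\ref{Barker}) holds with $\varrho(x)=r_k^+(x)/r_k^-(x+\delta_k)$ computed for the marked row. This identity of measures is equivalent to (\ref{DB}), so the marked row is a row state.

The value of $\Psi$ on the recentered tiling depends only on the exterior and on the position of the walker at the new origin. For $k\ne0$ it can therefore be included in $G$. It passes to the limit because the law of $\omega$ does not depend on $n$. This proves (i).

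For (ii), write the analogue of (\ref{Barker}) for the move $y\mapsto y+\delta_k$ in row $1$, conditionally on the exterior and on the earlier rows. This move does not affect $\Psi$, $\varphi$ or $\tilde H$. The likelihood ratio is (\ref{StepRatio}). By (b) and (\ref{Quasi}), on both sides we may replace $u_k(1)e^{H_k}$ by $ue^{H_k}=\varphi e^{\tilde H_k}$. In the limit we obtain the single-site conditional probabilities of (\ref{StepWeight}).
\end{proof}

\subsection{Uniqueness and extremality}

\begin{proposition}\label{Unique}
The measure $\nu$ is determined by $p$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{Local} with $\Psi=1$. By Proposition \ref{RowUnique}, row $0$ has law $\mu_\rho$. By Lemma \ref{Kernel}, given $\varphi$ and the past, the next step has law $Q_\varphi(x(0),\cdot)$. Since $\varphi$ is independent of $\omega$, the right side of (\ref{JumpDensity}) equals $p_2/(p_1+p_2)$ almost surely. It is strictly increasing in $\varphi$, so $\varphi$ is a constant determined by $p$. By stationarity in $t$, the rows form a Markov chain with marginal $\mu_\rho$ and kernel $Q_\varphi$. This determines $\bP$, and hence $\nu$.
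\end{proof}

Let $\mathfrak m$ be the law under $\nu$ of the set of occupied sites in a row. Its Palm measure is $\mu_\rho$, so $\mathfrak m$ is ergodic.

\begin{lemma}\label{RowExtremal}
A bounded measurable function $f$ of a row that is $\mathfrak m$-almost surely invariant under moves of single walkers is $\mathfrak m$-almost surely constant.
\end{lemma}
\begin{proof}
Let $\xi'$ and $\xi$ be the sets of occupied sites in rows $0$ and $1$. Both are functions of $\omega(\cdot,0)$. Choose an ergodic component of $\omega(\cdot,0)$ under horizontal shifts for which $\xi'$ and $\xi$ have law $\mathfrak m$ and the fraction $q$ of jumping walkers lies in $(0,1)$. For $s\in\{0,1\}$, the averages
\[
D_s^K(a)=\frac1K\sum_{b=a+1}^{a+K}\big|f(\tau_b\xi')-f(\tau_{b+s}\xi)\big|
\]
converge as $K\to\infty$ to the constant $d_s=\EE|f(\xi')-f(\tau_s\xi)|$.

Start the construction of Section \ref{S3.2} from the Palm version of this pair, so that $\eta_i\in\{0,1\}$ records the jump of walker $i$. By monotonicity of the rates, the dynamics keeps every $\eta_i$ in $\{0,1\}$. It preserves $\EE\eta_i=q$, because walker $0$ is frozen and each row keeps its law. We include $\eta$ itself in the limit $\Gamma$. By Lemma \ref{TwoLevel}, $\Gamma(\eta\equiv1)=q$ and $\Gamma(\eta\equiv0)=1-q$.

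The dynamics does not change the numbers $D_s^K(a)$, and the $n$ moving walkers of $\xi'$ occupy distinct sites in a fixed interval of length $O(n)$. By the ergodic theorem, under $\Gamma$ the average $D_s^K$ taken at the reference walker converges to $d_s$ in probability. On the event $\eta\equiv s$ this average vanishes. Both events have positive probability, so $d_0=d_1=0$. Thus $f(\xi)=f(\tau_1\xi)$ almost surely, and $f$ is constant by ergodicity.
\end{proof}

\begin{proposition}\label{Extremal}
The measure $\nu$ is an extreme point of the set of Gibbs measures.
\end{proposition}
\begin{proof}
Suppose that $\nu=(\nu_1+\nu_2)/2$ for Gibbs measures $\nu_1,\nu_2$. The density $\Psi=d\nu_1/d\nu$ is bounded and has a flip-invariant version. We apply Proposition \ref{Local} to all translates of $\Psi$.

Any given move in a row leaves some other walker fixed, and that walker can serve as the origin. Hence (i) and (\ref{DB}) show that the conditional expectation of $\Psi$ given the occupied sites of any one row is invariant under moves. By Lemma \ref{RowExtremal}, it equals one. So every row has law $\mathfrak m$ under $\nu_1$. By (ii) and Lemma \ref{Kernel}, under $\nu_1$ every step has conditional law $Q_\varphi$ given the past. Therefore $\nu_1=\nu$.
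\end{proof}

\section{Local limits}\label{S5}
The results so far describe the possible local limits of a large system, but do not say which slopes occur. In this section we exclude microscopic mixtures of slopes by computing the free energy, and then prove the main theorems.

\subsection{The free energy of a box}
Let $\Lambda(u)=-\int_0^u\log(2\sin s)\,ds$ be the Lobachevsky function. For a slope $p$ put $D=\theta p_0+p_1+p_2$ and
\begin{equation}\label{Sigma}
\sigma(p)=\frac D\pi\Big(\Lambda\Big(\frac{\pi\theta p_0}D\Big)+\Lambda\Big(\frac{\pi p_1}D\Big)+\Lambda\Big(\frac{\pi p_2}D\Big)\Big).
\end{equation}
For $\theta=1$ this is the entropy of lozenge tilings \cite{CKP}, which is continuous and concave, strictly concave on liquid slopes, and zero on the other slopes. In general, $\sigma$ is the homogeneous extension of that function evaluated at $(\theta p_0,p_1,p_2)$, so it has the same properties. The appearance of this entropy for general $\theta$ is due to Guionnet and Huang \cite{GuH24}. We give a direct derivation of the estimates we need.

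Let $\mathsf B_R=\br{0,R}^2$, and let $\En_R$ be the part of (\ref{Energy}) that comes from pairs of sites in $\br{0,R-1}^2$. The term of a pair of sites at distance $m$ is $O(m^{-2})$, and depends only on the heights adjacent to these two sites. In particular, the pairs that join an interval of length $\ell$ to its complement contribute $O(\log\ell)$ per row.

For a boundary condition on $\partial\mathsf B_R$, let $Z_R$ be the sum of $e^{\En_R}$ over its extensions to $\mathsf B_R$. A sequence of boundary conditions is {\em $p$-flat} if, up to additive constants, it is within $o(R)$ of $l_p$.

We compare boxes with cylinders. Consider tilings with $h(a+L,t)=h(a,t)+M$, where $M/L$ converges to a point of $(0,1)$. Their rows are periodic with period $\mathsf L=L+(\alpha-1)M$. Let $\Delta(x)=\prod_{1\le i<j\le M}2\sin(\pi(x_j-x_i)/\mathsf L)$. The second derivative of $\log(u^{-1}\sin(\pi u/\mathsf L))$ is $O(L^{-2})$ for $|u|\le3\mathsf L/4$. Representing each pair by its nearest periodic image, we thus obtain the following analogue of (\ref{AU}):
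\begin{equation}\label{Cyl}
\prod_{t=0}^{L-1}A^{\rm per}(x(t),x(t+1))=e^{\En_L+O(L\log L)}\Big(\frac{\Delta(x(L))}{\Delta(x(0))}\Big)^\alpha .
\end{equation}
By (\ref{Periodic}) and the $q$-binomial theorem, the sum of $A^{\rm per}$ over the steps with $r$ jumps is
\begin{equation}\label{Eigen}
\prod_{m=1}^r\frac{\sin(\pi\alpha(M+1-m)/\mathsf L)}{\sin(\pi\alpha m/\mathsf L)}=\exp\Big(L\,\sigma\Big(\frac{L-M}L,\frac{M-r}L,\frac rL\Big)+o(L)\Big),
\end{equation}
uniformly in $r$ and in the starting row.

\begin{lemma}\label{Upper}
For every slope $p$ and $p$-flat boundary conditions, $\log Z_R\le R^2\sigma(p)+o(R^2)$.
\end{lemma}
\begin{proof}
Suppose first that $p$ is liquid. By (E1), we can surround $\mathsf B_R$ with a fixed tiled collar and obtain a box of side $L=R+o(R)$ with boundary values $\lfloor(Ma-rt)/L\rfloor$, where $M=\lfloor(p_1+p_2)L\rfloor$ and $r=\lfloor p_2L\rfloor$. This changes the interaction by $o(R^2)$. Each extension is now a tiling of the cylinder with $\Delta(x(L))=\Delta(x(0))$ and with $rL$ jumps in total. There are $e^{O(L\log L)}$ ways to distribute these jumps among the rows. The bound follows from (\ref{Cyl}), (\ref{Eigen}) and the concavity of $\sigma$.

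Suppose next that $p_s=0$ for some $s$. Summing (\ref{Types}) shows that every extension has $o(R^2)$ sites of type $s$. These sites and the boundary values determine $h$, so there are $e^{o(R^2)}$ extensions. Moreover, two consecutive walkers have different types only $o(R^2)$ times. For $s=0$ this is because a site of type $2$ cannot be immediately followed by one of type $1$. Hence there are at most $\min(R^2,m\cdot o(R^2))$ interacting pairs at distance $m$, and $\En_R=o(R^2)$.
\end{proof}

An {\em averaged limit} of a sequence of random tilings of $\mathsf B_R$ is a subsequential weak limit of their laws as seen from a uniform point of the box. It is a translation-invariant measure on $\Omega$. We write $\mathrm{Ent}$ for Shannon entropy.

\begin{lemma}\label{OneSlope}
Let $P_R$ be laws on height functions on $\mathsf B_R$ modulo constants, whose expected densities of types converge to a liquid slope $p$. Suppose that
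\[
\mathrm{Ent}(P_R)+\EE\,\En_R\ge R^2\sigma(p)-o(R^2).
\]
Then almost every ergodic component of every averaged limit has slope $p$. Moreover, $\sup_{\mathsf B_R}|h-h(0)-l_p|=o(R)$ in probability.
\end{lemma}
\begin{proof}
Let $\nu$ be an averaged limit, and let $\mathbf p$ be the slope of its random ergodic component, so that $\EE_\nu\mathbf p=p$. Cut $\mathsf B_R$ into boxes of side $\ell$, and average over the position of the grid. By subadditivity and concavity of entropy,
\[
\sigma(p)\le\ell^{-2}\big(\mathrm{Ent}(\nu|_{\mathsf B_\ell})+\EE_\nu\En_\ell\big)+O\Big(\frac{\log\ell}\ell\Big)\le\ell^{-2}\,\EE_\nu\log Z_\ell+O\Big(\frac{\log\ell}\ell\Big).
\]
In the second inequality we conditioned on the boundary values, whose entropy is $O(\ell)$. These boundary values are almost surely $\mathbf p$-flat as $\ell\to\infty$, and $\ell^{-2}\log Z_\ell$ is bounded. Lemma \ref{Upper} therefore gives $\sigma(p)\le\EE_\nu\sigma(\mathbf p)$. By strict concavity at $p$, we have $\mathbf p=p$ almost surely.

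It follows that for large fixed $\ell$ the increments of $h-l_p$ over $\ell$ steps, in either coordinate direction, have average absolute value $o(\ell)$ as $R\to\infty$. Since $h$ is Lipschitz, this gives the last assertion.
\end{proof}

\begin{lemma}\label{Lower}
For liquid $p$ and $p$-flat boundary conditions, $\log Z_R\ge R^2\sigma(p)-o(R^2)$.
\end{lemma}
\begin{proof}
Take $M$ and $r$ as in the proof of Lemma \ref{Upper}. Consider the tilings of the cylinder that have $h(a,0)=\lfloor Ma/L\rfloor$ and exactly $r$ jumps in each of $L$ steps. Hadamard's inequality gives $\Delta(x(L))\le M^{M/2}$. Since $x_i(0)=i\mathsf L/M+O(1)$, we also have $\Delta(x(0))\ge e^{-CL\log L}$. By (\ref{Cyl}) and (\ref{Eigen}), the sum of $e^{\En_L}$ over these tilings is at least $\exp(L^2\sigma(p)-o(L^2))$.

Apply Lemma \ref{OneSlope} to the law proportional to $e^{\En_L}$ on this set. It shows that at least half of the sum comes from height functions within $o(L)$ of $l_p$. Take $L=\lfloor(1-\varepsilon)R\rfloor$. By (E1), each of these height functions can be placed in the middle of $\mathsf B_R$ and joined to the given boundary values. This changes the interaction by $O(\varepsilon R^2)$, and $\varepsilon$ is arbitrary.
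\end{proof}

\subsection{Proofs of Theorems \ref{Main1} and \ref{Main2}}

\begin{proposition}\label{Box}
Let $p$ be liquid. Then there is an ergodic Gibbs measure $\nu_p$ of slope $p$. Moreover, for every local $F$ and $\varepsilon>0$ there are $\delta>0$ and $R_0$ with the following property. Let $R\ge R_0$, and let $\omega$ be a random tiling whose height function is deterministic outside the interior of $\mathsf B_R$ and is within $\delta R$ of $l_p$ on $\partial\mathsf B_R$. Suppose that every flip in the interior multiplies its probability by $\exp(\En(\tilde\omega)-\En(\omega))$, up to a factor in $[e^{-\delta/R},e^{\delta/R}]$. Then
\[
\PP\Big(\Big|\frac1{R^2}\sum_{z\in\mathsf B_R}F(\tau_z\omega)-\nu_p(F)\Big|>\varepsilon\Big)\le\varepsilon .
\]
\end{proposition}
\begin{proof}
Consider any sequence of such tilings with $R\to\infty$ and $\delta\to0$. Such sequences exist, since one can take $\lfloor l_p\rfloor$ outside the box. Any two extensions of the boundary values are joined by $O(R^3)$ flips, and the interaction across $\partial\mathsf B_R$ is $O(R\log R)$. Hence each extension has probability $Z_R^{-1}\exp(\En_R+o(R^2))$.

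By Lemma \ref{Lower}, the hypothesis of Lemma \ref{OneSlope} holds. Every averaged limit is a Gibbs measure, since the flip ratios are continuous, and its ergodic components have slope $p$. This proves existence. By Proposition \ref{Unique}, every averaged limit equals $\nu_p$.

For each fixed $\ell$, the triangle inequality now gives
\[
\limsup_{R\to\infty}\EE\Big|\frac1{R^2}\sum_{z\in\mathsf B_R}F(\tau_z\omega)-\nu_p(F)\Big|\le\EE_{\nu_p}\Big|\frac1{|\mathsf B_\ell|}\sum_{z\in\mathsf B_\ell}F(\tau_z\omega)-\nu_p(F)\Big|.
\]
The right side tends to zero as $\ell\to\infty$, because $\nu_p$ is ergodic. As the sequence was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Existence, uniqueness and extremality are Propositions \ref{Box}, \ref{Unique} and \ref{Extremal}. If $p'$ is close enough to $p$, then for large $R$ the boundary condition $\lfloor l_{p'}\rfloor$ satisfies the hypothesis of Proposition \ref{Box} for both slopes. For $\varepsilon<1/2$ this gives $|\nu_p(F)-\nu_{p'}(F)|\le2\varepsilon$, which proves continuity.
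\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
By continuity and a covering argument, the constants $\delta$ and $R_0$ in Proposition \ref{Box} can be chosen uniformly for $p$ in a compact set of liquid slopes.

Divide the plane into squares of a small side $\gamma$, and consider the finitely many that meet $\mathcal U$. Each corresponds to a lattice box of side $R\sim\gamma N$. By Lemma \ref{JackLemma} and (\ref{Slow}), the conditional law in this box given the rest of the array satisfies the flip condition of Proposition \ref{Box} with $\delta=2C_0\gamma$.

Almost every point of $\mathcal U\cap\mathcal L$ is a density point of this set, a point of differentiability of $\mathfrak h$ and a Lebesgue point of $\nabla\mathfrak h$. Fix $\varepsilon>0$. We can choose first a compact set $\mathcal K$ of liquid slopes, then the corresponding $\delta$, and then $\gamma$, so that the following holds. Up to a set of expected area at most $\varepsilon$, the set $\mathcal U\cap\mathcal L$ is a union of squares, on each of which $\mathfrak h$ is within $\delta\gamma/2$ of an affine function of some slope $p\in\mathcal K$, and $\nu_{p(z)}(F)$ is within $\varepsilon$ of $\nu_p(F)$ on average.

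By (\ref{Shape}), the boundary values of $h$ on these squares eventually satisfy the hypothesis of Proposition \ref{Box}. Apply that proposition conditionally in every square. The expected absolute value of the integral in (\ref{Quenched}) then has upper limit at most $C\varepsilon$, where $C$ depends only on $F$ and $\mathcal U$. This proves (\ref{Quenched}).

Suppose now that $\mathfrak h$ is deterministic, and let $\nu_{N,z}$ be the law of $\tau_{\lfloor Nz\rfloor}\omega_N$. The maps $z\mapsto\nu_{N,z}$ take values in a compact metric space. Along a subsequence they generate a Young measure $(\Theta_z)_{z\in\mathcal U\cap\mathcal L}$, where each $\Theta_z$ is a law on probability measures on $\Omega$. By Lemma \ref{JackLemma} and (\ref{Slow}), $\Theta_z$ is carried by the compact convex set of Gibbs measures. Taking expectations in (\ref{Quenched}) for all Borel subsets of $\mathcal U$, we see that the barycenter of $\Theta_z$ is $\nu_{p(z)}$ for almost every $z$. Since $\nu_{p(z)}$ is an extreme point, $\Theta_z$ is the point mass at $\nu_{p(z)}$. Thus $\nu_{N,z}\to\nu_{p(z)}$ in Lebesgue measure on $\mathcal U\cap\mathcal L$, which is (\ref{Typical}).
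\end{proof}

\end{document}
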